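\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
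\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{The strong geometric lemma in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every Carnot group of step $s$, intrinsic Lipschitz graphs of codimension $1$ satisfy the strong geometric lemma for all exponents greater than $2s$. In the free Carnot groups of step $s$, the lemma fails for all exponents less than $2s$. The positive result applies to every Ahlfors regular boundary with corkscrews on both sides, and $2s$ can be lowered to a number computed from the Lie algebra. This also determines the critical exponent for all groups of step $2$ and all groups of unitriangular matrices.

In step greater than $2$, a set with constant horizontal normal need not be a half-space. The main new ingredient is a better-than-quadratic bound on the proportion of thin boxes in which such a set fails to be flat.
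\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\R^n$ be a Lipschitz graph, and let $\beta(x,r)$ be the mean distance from $\Gamma\cap B(x,r)$ to the best approximating plane, divided by $r$. Rademacher's theorem implies that $\beta(x,r)\to0$ as $r\to0$ for almost every $x$. A theorem of Dorronsoro \cite{Dor} makes this quantitative: the squares of the $\beta$--numbers satisfy a Carleson condition. This estimate is known as the strong geometric lemma. Jones \cite{Jon} used a version of it to bound the Cauchy integral, and David and Semmes \cite{DS} showed that it characterizes the uniformly rectifiable sets among Ahlfors regular sets.

The same question can be asked in a Carnot group $G$ of homogeneous dimension $Q$. Let $\Gamma\subset G$ be Ahlfors $(Q-1)$--regular and let $\mu=\mathcal{H}^{Q-1}|_\Gamma$. For $p\ge1$, put
\[
\beta_{\Gamma,p}(x,r)=\inf_P\left(r^{1-Q}\int_{B(x,r)}\Big(\frac{d(x',P)}{r}\Big)^p\ud\mu(x')\right)^{1/p},
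\]
where $P$ ranges over the vertical hyperplanes. We say that $\Gamma$ satisfies the \emph{strong geometric lemma with exponent $q$} if
\begin{equation}\label{eq:sgl}
\int_0^R\int_{B(x_0,R)}\beta_{\Gamma,1}(x,r)^q\ud\mu(x)\frac{\ud r}{r}\le CR^{Q-1}\qquad\text{for all }x_0\in\Gamma,\ R>0.
\end{equation}

In the Heisenberg groups $\HH_n$, this condition is well understood for intrinsic Lipschitz graphs. The weak geometric lemma was proved in \cite{CFO,NY1} and extended to Semmes surfaces in \cite{FOR}. Chousionis, Li, and Young \cite{CLY1} proved \eqref{eq:sgl} with $q=2$ when $n\ge2$. In the course of showing that the Riesz transform can be unbounded on intrinsic Lipschitz graphs in $\HH_1$, they found that \eqref{eq:sgl} fails there for $q<4$ \cite{CLY2}. They later proved it for $q=4$ \cite{CLY3}. Both results in $\HH_1$ build on the work of Naor and Young on foliated corona decompositions \cite{NY2}. Geometric lemmas are also known for low-dimensional graphs in $\HH_n$ \cite{CFZ}, and Ryoo \cite{Ryo} proved Dorronsoro's theorem for functions on any Carnot group.

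These results do not say which exponents to expect for hypersurfaces in other groups, or whether any exponent works. There is a basic obstacle in step greater than $2$. In step $2$, a set with constant horizontal normal is a vertical half-space \cite{FSSC}. This is false already in the Engel group \cite{FSSC,BL1}, so bounds on the oscillation of the normal do not directly imply flatness. In this paper we prove that the strong geometric lemma nevertheless holds in every Carnot group.

Let $G$ be a nonabelian Carnot group with Lie algebra $V_1\oplus\dots\oplus V_s$. For a hyperplane $H\subset V_1$ and $2\le k\le s$, let $j_k(H)$ be the least $j$ such that $V_k$ is spanned by brackets $[v_1,[v_2,\dots[v_{k-1},v_k]\dots]]$ of elements of $V_1$ in which at most $j$ of the $v_i$ lie outside $H$. Then $j_k(H)\le k-1$. Define
\[
q_+(G)=\max_k\max_H\frac{2k}{k-j_k(H)},\qquad q_-(G)=\max_k\min_H\frac{2k}{k-j_k(H)},
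\]
so that $2\le q_-(G)\le q_+(G)\le 2s$. We call an open set \emph{$\Lambda$--regular} if its boundary is Ahlfors $(Q-1)$--regular and it has interior and exterior corkscrews, all with constant $\Lambda$; see Section~\ref{sec:domains}. The region above an intrinsic Lipschitz graph is an example.

\begin{thm}\label{thm:main}
Let $G$ be a nonabelian Carnot group of step $s$, and let $\Gamma$ be the boundary of a $\Lambda$--regular set. If $q>q_+(G)$, and in particular if $q>2s$, then
\[
\int_0^R\int_{B(x_0,R)}\beta_{\Gamma,q}(x,r)^q\ud\mu(x)\frac{\ud r}{r}\lesssim_{G,\Lambda,q}R^{Q-1}
\]
for all $x_0\in\Gamma$ and $R>0$.
\end{thm}

Since $\beta_{\Gamma,1}\lesssim\beta_{\Gamma,q}$, this implies \eqref{eq:sgl}. It also implies that $\beta_{\Gamma,1}(x,r)\to0$ for almost every $x$. By comparison, the theorem of Ambrosio, Kleiner, and Le~Donne \cite{AKL} on sets of finite perimeter gives flatness along some sequence of radii.

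The next theorem extends the examples of \cite{CLY2} to all groups. It shows that the exponent must in general grow with the step.

\begin{thm}\label{thm:sharp}
Let $G'$ be a nonabelian graded quotient of $G$ and let $1\le q<q_-(G')$. There are $\lambda,R>0$, a sequence of $\lambda$--intrinsic Lipschitz graphs $\Gamma_n\subset G$, and points $x_n\in\Gamma_n$ such that
\[
\lim_{n\to\infty}\int_0^R\int_{\Gamma_n\cap B(x_n,R)}\beta_{\Gamma_n,1}(x,r)^q\ud\mathcal{H}^{Q-1}(x)\frac{\ud r}{r}=\infty.
\]
\end{thm}

Let the \emph{critical exponent} $q_c(G)$ be the infimum of the $q$ for which \eqref{eq:sgl} holds on all $\lambda$--intrinsic Lipschitz graphs with $C=C(G,\lambda,q)$.

\begin{cor}\label{cor:examples}
Let $G$ be a nonabelian Carnot group of step $s$. Then $2\le q_c(G)\le 2s$, and the following hold.
\begin{enumerate}
\item If $G$ is free, then $q_c(G)=2s$.
\item If $\HH_1$ is not a graded quotient of $G$, then $q_c(G)=2$.
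\item If $\HH_1$ is a graded quotient of $G$, then $q_c(G)\ge4$. Equality holds if $s=2$ or if $G$ is the group of unitriangular $d\times d$ matrices, $d\ge3$.
\end{enumerate}
\end{cor}

The proof of Theorem~\ref{thm:main} takes place on \emph{boxes}. A box of length $A$ and thickness $h=\eps A$ consists of the points that can be reached by moving distance $A$ in horizontal directions tangent to $\Gamma$ and distance $h$ in the normal direction. Boxes take the place of the pseudoquads of \cite{NY2}. As in \cite{RS}, we compare them by lifting to a free group. When $\eps=t^{q_+(G)/2}$, a box of thickness $h$ reaches across a ball of radius $h/t$. We thus need to show that, at a typical point, the box with a given value of $\eps$ is flat at all but roughly $\eps^{-2}$ scales.

A martingale argument shows that, outside roughly this many scales, the domain looks in each box like a set with constant normal. It is not enough to know that such sets are flat in most places, because a small proportion of bad boxes at every scale has infinite sum. We prove that when the length of the boxes is multiplied by $\tau<1$, the proportion of bad boxes is $O(\tau^{2+c})$ with $c>0$ (Proposition~\ref{prop:model}). This beats the factor $\tau^{-2}$ by which $\eps^2$ grows, so each bad box can be charged to a longer box in which the normal oscillates.

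The gain comes from the fact that the perimeter density of a set with constant normal is a nonnegative polynomial along each invariant direction. The use of conjugation to produce new monotone directions goes back to \cite{FSSC,AKL}, and we also use the cone property of sets with constant normal from \cite{BL2}.

At $q=q_+(G)$ our argument gives only a weak-type bound with a logarithmic loss, namely \eqref{eq:weak}. In particular, it does not recover the endpoint results of \cite{CLY1,CLY3}. This leaves two natural problems.

\begin{question}
Does Theorem~\ref{thm:main} hold for $q=q_+(G)$?
\end{question}

\begin{question}
What is $q_c(G)$ when our two bounds differ? For the Engel group, they give $4\le q_c(G)\le6$.
\end{question}

\subsection{Roadmap}
Section~\ref{sec:prelims} fixes notation and introduces boxes. In Section~\ref{sec:construction} we construct bumpy graphs, and in Section~\ref{sec:lower} we use them to prove Theorem~\ref{thm:sharp}. The remaining sections are independent of these two. In Section~\ref{sec:constant} we study sets with constant normal in a free group. In Section~\ref{sec:monotone} we show that a regular set is close to one of these in most boxes. We combine the two in Section~\ref{sec:counting}, and we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:examples} in Section~\ref{sec:proof}.

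\section{Preliminaries}\label{sec:prelims}

We write $a\lesssim b$ if $a\le Cb$. Unless we say otherwise, $C$ and $c$ denote positive constants that depend only on $G$ and $\Lambda$. A \emph{dyadic} number is an integer power of $2$.

\subsection{Carnot groups}
We identify $G$ with its Lie algebra and fix an inner product for which the layers are orthogonal. Let $m=\dim V_1$. We write $x_k$ for the component of $x$ in $V_k$, and we put $\bar x=x_1$; the map $x\mapsto\bar x$ is a homomorphism. Let $d$ be the Carnot--Carath\'eodory metric, let $\|x\|=d(0,x)$, and let $B(x,r)$ denote closed balls. Then $\|x\|\approx\max_k|x_k|^{1/k}$, and consequently
\begin{equation}\label{eq:conj}
\|x^{-1}bx\|\lesssim\|b\|^{1/s}\qquad\text{if }\|x\|,\|b\|\le1.
\end{equation}
Haar measure is denoted by $|\cdot|$ and is invariant on both sides. Elements of the Lie algebra act as left-invariant vector fields, and $\nabla$ is the horizontal gradient. A \emph{vertical hyperplane} is a set $P=\{x:\langle\nu,\bar x\rangle=a\}$ with $\nu\in V_1$ a unit vector. In this case $d(x,P)=|\langle\nu,\bar x\rangle-a|$.

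\subsection{Regular sets and intrinsic Lipschitz graphs}\label{sec:domains}
Let $E\subset G$ be open, let $\Gamma=\partial E$, and let $\mu=\mathcal{H}^{Q-1}|_\Gamma$. We say that $E$ is \emph{$\Lambda$--regular} if, for all $x\in\Gamma$ and $r>0$,
\[
\Lambda^{-1}r^{Q-1}\le\mu(B(x,r))\le\Lambda r^{Q-1}
\]
and each of $B(x,r)\cap E$ and $B(x,r)\setminus\overline E$ contains a ball of radius $r/\Lambda$.

Let $\Gamma_t=\{x:d(x,\Gamma)\le t\}$. A covering argument gives $|\Gamma_t\cap B(x,r)|\lesssim tr^{Q-1}$ for all $x\in G$ and $t\le r$. Approximating $\one_E$ by $\min\{1,d(\cdot,E^c)/t\}$, we see that its distributional horizontal gradient is a $V_1$--valued measure $D\one_E$ with
\begin{equation}\label{eq:per}
|D\one_E|(B(x,r))\lesssim r^{Q-1}.
\end{equation}

Fix a unit vector $Y\in V_1$. Let $Y^t=\exp(tY)$, $y(x)=\langle Y,\bar x\rangle$, and $W=\ker y$. Following \cite{CLY2}, we describe a graph by a function $\phi\colon G\to\R$ that is constant on the cosets $x\langle Y\rangle$, and we put $\Gamma_\phi=\{y=\phi\}$. We say that $\phi$ and $\Gamma_\phi$ are \emph{$\lambda$--intrinsic Lipschitz} if
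\[
|\phi(xw)-\phi(x)|\le\lambda\|w\|\qquad\text{for all }x\in\Gamma_\phi,\ w\in W.
\]
In this case $\{y>\phi\}$ is $\Lambda$--regular with $\Lambda=\Lambda(G,\lambda)$, and $\mu$ is comparable to the measure obtained by lifting the Haar measure of $W$ to $\Gamma_\phi$ along cosets of $\langle Y\rangle$; see \cite{FS}.

\subsection{Boxes}
Let $F$ be the free Carnot group of rank $m$ and step $s$, with orthonormal generators $\sX_1,\dots,\sX_{m-1},\sY$. Let $\sy\colon F\to\R$ be the $\sY$--coordinate. We denote balls in $F$ by $\sB(u,r)$, and we put $\sB(r)=\sB(0,r)$. Any linear map from the first layer of $F$ to the first layer of $G$ or $F$ extends to a homomorphism. In particular, for $a,b>0$ there is an automorphism $D_{a,b}$ of $F$ that multiplies each $\sX_i$ by $a$ and $\sY$ by $b$. It is $\max\{a,b\}$--Lipschitz.

For each unit vector $\nu\in V_1$, fix an orthonormal basis $X_1,\dots,X_{m-1}$ of $\nu^\perp$. For $0<h\le A$, define $T=T_{\nu,A,h}\colon F\to G$ by
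\[
T\sX_i=AX_i,\qquad T\sY=h\nu.
\]
This map is $A$--Lipschitz. The sets $xT(\sB(1))$ are the boxes of the introduction.

\begin{lemma}\label{lem:contain}
There is an $R_0\ge4$ with the following property. Let $0<t\le1$, let $h=tr$, and suppose that $h/A\le t^{q_+(G)/2}$. If $\|x\|\le3r$ and $|\langle\nu,\bar x\rangle|\le11h$, then $x\in T_{\nu,A,h}(\sB(R_0-1))$.
\end{lemma}

\begin{proof}
Let $\eps=h/A$. Since $\eps\le t$, we have $r\le A$, so $x_1$ has a bounded preimage. Let $k\ge2$ and $j=\max_Hj_k(H)$. For every orthonormal frame $X_1,\dots,X_{m-1},\nu$, the $k$--fold brackets of frame vectors that contain $\nu$ at most $j$ times span $V_k$. The set of frames is compact, so $x_k$ is a combination of these brackets with coefficients $O(r^k)$. If a bracket contains $\nu$ exactly $i\le j$ times, then the corresponding term has a preimage of size $O(r^kA^{i-k}h^{-i})$. Finally, $r^kA^{i-k}h^{-i}=t^{-k}\eps^{k-i}\le1$.
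\end{proof}

\begin{lemma}\label{lem:layer}
Let $E$ be $\Lambda$--regular and let $T=T_{\nu,A,h}$. For $x\in G$, $\rho\ge1$, and $t\le h$,
\[
|\{u\in\sB(\rho):xT(u)\in\Gamma_t\}|\lesssim_\rho t/h.
\]
\end{lemma}

\begin{proof}
Let $D=D_{h/A,1}$. The surjective homomorphism $TD=T_{\nu,h,h}$ pushes Haar measure on $\sB(1)$ to a measure on $B(0,h)$ with density $O(h^{-Q})$. Hence, for every $u$, the set of $b\in\sB(1)$ with $xT(uD(b))\in\Gamma_t$ has measure $O(t/h)$. Integrate over $u\in\sB(\rho+1)$, and use right-invariance and the inclusion $D\sB(1)\subset\sB(1)$.
\end{proof}

\section{Construction}\label{sec:construction}

As in \cite{NY2,CLY2}, we add successive layers of long, thin bumps to a vertical hyperplane, and we stop wherever the slope becomes large. We are free to separate the scales as widely as we like. This lets us use weak convergence in place of the orthogonality estimates of those papers. In this section, constants depend only on $G$.

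Let $j=\min_Hj_s(H)$ and $\alpha=1-j/s$. Let $U=W\cap B(0,1)$, and normalize the Haar measure of $W$ so that $|U|=1$. Let $X_1,\dots,X_{m-1}$ be an orthonormal basis of $Y^\perp\subset V_1$. The \emph{slope} of a smooth $\phi$ is the restriction $g$ of $(X_1\phi,\dots,X_{m-1}\phi)$ to $\Gamma_\phi$. We also view $g$ as a function on $W$. We call $\phi$ \emph{admissible} if it is smooth, vanishes on $W\setminus B(0,2)$, and satisfies $\sup|\phi|<1$ and $|g|\le2$.

\begin{lemma}\label{lem:bump}
There are $\lambda_0,\eps_0>0$ with the following property. Let $\phi$ be admissible and $\lambda$--intrinsic Lipschitz, with $\lambda\ge\lambda_0$, and let $0<\eps<\eps_0$. For all sufficiently small $h$, there is an admissible $\phi'$, with slope $g'$, such that:
\begin{enumerate}
\item $|\phi'-\phi|\le h$, and $\phi'$ is $(\lambda+o(1))$--intrinsic Lipschitz as $h\to0$;
\item $|g'-g|\lesssim\eps$, and $g'\to g$ weakly in $L_2(W)$ as $h\to0$;
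\item there are a Borel set $\cG\subset W\cap B(0,2)$ with $|\cG|\gtrsim|U\cap\{|g|\le1\}|$ and a Borel map $w\mapsto Z_w$ from $\cG$ to a finite subset of $V_s$ such that $w\mapsto wZ_w$ is injective and
\[
\|Z_w\|\lesssim h\eps^{-\alpha},\qquad|\phi'(wZ_w)-\phi'(w)|\gtrsim h.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=h/\eps$ and $f=y-\phi$, so that $Yf=1$. For $x\in\Gamma_\phi$, let $T_x\colon F\to G$ send $\sX_a$ to $A(X_a+g_a(x)Y)$ and $\sY$ to $hY$. The sets $B_x(\rho)=xT_x(\sB(\rho))$ are balls for a Carnot--Carath\'eodory norm $\|\cdot\|_x$ on $G$, so $|B_x(\rho)|=\rho^Q|B_x(1)|$. As $h\to0$, the norms at points within $O(A)$ of each other agree up to a factor $1+o(1)$. Taylor's theorem gives
\begin{equation}\label{eq:taylor}
f(xT_x(w))=h\sy(w)+o(h)\qquad\text{for }\|w\|\le100.
\end{equation}

Let $\Gamma^*$ be the part of $\Gamma_\phi$ lying over $U\cap\{|g|\le1\}$. Choose a maximal family of points $x_i\in\Gamma^*$ such that the balls $B_{x_i}(20)$ are disjoint. Then the balls $B_{x_i}(50)$ cover $\Gamma^*$. Fix a smooth probability density $\omega$ supported in $\sB(1)$, and put
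\[
b_i(x)=\int_F\one_{B_{x_i}(2)}(xT_{x_i}(w))\,\omega(w)\ud w.
\]
This function is smooth, equals $1$ on $B_{x_i}(1)$, and vanishes outside $B_{x_i}(3)$. Moving derivatives onto $\omega$ gives
\[
|(X_a+g_a(x_i)Y)b_i|\lesssim A^{-1},\qquad|Yb_i|\lesssim h^{-1}.
\]
Let $f'=f+c_0h\sum_ib_i$, where the constant $c_0\le\frac12$ is so small that $Yf'\ge\frac12$. The zero set of $f'$ is the graph of a smooth function $\phi'$ with $|\phi'-\phi|\le h$.

We first prove (2). On the support of $b_i$ we have $(X_a+g_a(x_i)Y)f'=O(\eps)$, so $g'=g(x_i)+O(\eps)$ there. At the other points of $\Gamma_{\phi'}$, we have $g'=g$. This proves the bound in (2), and it shows that $\phi'$ is admissible. The distribution $X_a\one_{\{y>\phi'\}}$ is $-g_a'$ times the lift of Haar measure to $\Gamma_{\phi'}$. Since $\phi'\to\phi$ uniformly and $g'$ is bounded, it follows that $g'\to g$ weakly.

Next we prove (1). Choose $r_0>0$, independent of $h$, such that $|\nabla f|\le4$ within distance $2r_0$ of $\Gamma_\phi$. Then $|\nabla f'|\lesssim1$ on the same set. Let $x\in\Gamma_{\phi'}$ and $w\in W$. If $\|w\|\le r_0$, then
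\[
|\phi'(xw)-\phi'(x)|\le2|f'(xw)|\le\lambda_0\|w\|
\]
for a suitable constant $\lambda_0$. If $\|w\|>r_0$, write $x=x_0Y^t$ with $x_0\in\Gamma_\phi$ and $|t|\le h$. Then
\[
|\phi'(xw)-\phi'(x)|\le\lambda\|Y^twY^{-t}\|+2h\le(\lambda+o(1))\|w\|.
\]

Finally we prove (3). Let $H$ be the span of the vectors $X_a+g_a(x_i)Y$. Since $j_s(H)\ge j$, some unit vector $Z\in V_s$ is orthogonal to all brackets with fewer than $j$ factors outside $H$. Thus $|\langle Z,T_{x_i}(w)\rangle|\lesssim A^{s-j}h^j$ for $\|w\|\le10$. Let $Z_i$ be a multiple of $Z$ with $\|Z_i\|_{x_i}=10$. Then $|Z_i|\lesssim A^{s-j}h^j$, so $\|Z_i\|\lesssim h\eps^{-\alpha}$.

Let $x\in\Gamma_\phi\cap B_{x_i}(\frac12)$. Then $xY^{-c_0h}\in B_{x_i}(1)$, so $\phi'(x)=\phi(x)-c_0h$. On the other hand, $Z_i$ is central and $|Z_i|=o(h)$, so $\phi(xZ_i)=\phi(x)+o(h)$. The point of $\Gamma_\phi$ on the coset of $xZ_i$ therefore lies in $B_{x_i}(11)\setminus B_{x_i}(9)$, where $f'=f$. Hence
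\[
\phi'(xZ_i)-\phi'(x)=c_0h+o(h).
\]
Let $\cG$ be the projection to $W$ of $\bigcup_i\Gamma_\phi\cap B_{x_i}(\frac12)$, and let $Z_w=Z_i$ on the $i$th piece. The map $w\mapsto wZ_w$ is injective because the balls $B_{x_i}(11)$ are disjoint. By \eqref{eq:taylor} and Fubini's theorem, the projections of $\Gamma_\phi\cap B_{x_i}(\frac12)$ and $\Gamma_\phi\cap B_{x_i}(50)$ both have measure comparable to $|B_{x_i}(1)|/h$. This gives the lower bound on $|\cG|$.
\end{proof}

\begin{prop}\label{prop:construction}
There is a $\lambda>0$ such that for every small $\eps>0$, there are an admissible $\lambda$--intrinsic Lipschitz function $\phi$, an integer $N\gtrsim\eps^{-2}$, and radii $r_0,\dots,r_{N-1}\in(0,1)$ with $r_{i+1}<r_i/4$ that have the following property. For each $i$, there are a Borel set $\cG_i\subset W\cap B(0,2)$ with $|\cG_i|\gtrsim1$ and a Borel map $w\mapsto Z_w$ from $\cG_i$ to a finite subset of $V_s$ such that $w\mapsto wZ_w$ is injective and
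\[
\|Z_w\|\le r_i,\qquad|\phi(wZ_w)-\phi(w)|\gtrsim\eps^\alpha r_i.
\]
\end{prop}

\begin{proof}
Start with $\phi_0=0$, and obtain $\phi_{i+1}$ from $\phi_i$ by Lemma~\ref{lem:bump} with $h=h_i$. Choose $h_i$ so small that the Lipschitz constant increases by at most $2^{-i}$, the ratio $h_i/h_{i-1}$ is less than a small constant, and the slopes satisfy
\[
|\langle g_i,g_{i+1}-g_i\rangle_{L_2(W)}|\le\eps^2.
\]
Then $\|g_i\|_2^2\lesssim i\eps^2$. By Chebyshev's inequality, $|U\cap\{|g_i|\le1\}|\ge\frac12$ for $i\le N=\lfloor c\eps^{-2}\rfloor$. Let $\phi=\phi_N$ and $r_i=Ch_i\eps^{-\alpha}$. Since $|\phi-\phi_{i+1}|\le2h_{i+1}$, part (3) of the lemma at step $i$ remains true for $\phi$.
\end{proof}

\section{Lower bounds on $\beta$--numbers}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
After removing layers from the top of $G'$, we may assume that $q<2/\alpha$, where $\alpha$ is defined for $G'$ as in Section~\ref{sec:construction}. Let $\pi\colon G\to G'$ be the quotient map, and give $G'$ the quotient inner product. Let $\phi$ be given by Proposition~\ref{prop:construction} in $G'$. Lift the graph direction to a unit vector $Y\in V_1$ orthogonal to $\ker\pi$. Then $\Gamma=\Gamma_{\phi\circ\pi}$ is a $\lambda$--intrinsic Lipschitz graph in $G$. We may replace $\mu$ by the lift of Haar measure on $W$.

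Fix $i$ and let $r=r_i$. Let $\widetilde\cG$ be the set of $p\in\Gamma$ such that $\pi(p)$ lies over a point $w\in\cG_i$. Let $x\in\Gamma$ and $p\in\widetilde\cG\cap B(x,r)$. Let $\widetilde Z$ be the lift of $Z_w$ of least Euclidean norm, and let $p^*$ be the point of $\Gamma$ on the coset $x\widetilde Zx^{-1}p\langle Y\rangle$. Then $p^*\in B(x,Cr)$. Since $Z_w$ is central in $G'$,
\[
\overline{p^*}-\bar p=(\phi(wZ_w)-\phi(w))Y.
\]
The map $p\mapsto p^*$ is injective. It preserves $\mu$, because it is piecewise a left translation of $W$.

Let $P$ be a vertical hyperplane with unit normal $\nu$. If $|\langle\nu,Y\rangle|\ge c$, then $d(p,P)+d(p^*,P)\gtrsim\eps^\alpha r$, so
\begin{equation}\label{eq:lowerbeta}
\int_{B(x,Cr)}d(\cdot,P)\ud\mu\gtrsim\eps^\alpha r\,\mu(\widetilde\cG\cap B(x,r)).
\end{equation}
If $|\langle\nu,Y\rangle|<c$, choose a unit vector $X\in V_1\cap W$ with $\langle\nu,X\rangle\ge\frac12$. Let $x'$ be the point of $\Gamma$ on the coset of $x\exp(rX)$. When $c$ is small, $\langle\nu,\overline{x'}-\bar x\rangle\ge r/4$, so $x$ or $x'$ is at distance at least $r/8$ from $P$. By Ahlfors regularity, the integral in \eqref{eq:lowerbeta} is then $\gtrsim r^Q$. Thus \eqref{eq:lowerbeta} holds for every $P$.

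For a large constant $R$, we have $\mu(\widetilde\cG\cap B(0,R/4))\gtrsim1$. Fubini's theorem and H\"older's inequality now give
\[
\int_{B(0,R/2)}\beta_{\Gamma,1}(x,\rho)^q\ud\mu(x)\gtrsim\eps^{\alpha q}\qquad\text{for }\rho\in[Cr_i,2Cr_i].
\]
These intervals are disjoint. The integral in the theorem, centered at the point of $\Gamma$ over $0$, is therefore $\gtrsim N\eps^{\alpha q}\gtrsim\eps^{\alpha q-2}$. This tends to infinity as $\eps\to0$.
\end{proof}

\section{Sets with constant normal}\label{sec:constant}

This section takes place in the free group $F$. Its constants depend only on $m$, $s$, and the number $R_0$ of Lemma~\ref{lem:contain}.

\subsection{Monotonicity and inversion}
For $0<\sigma\le\frac12$, let $\cS_\sigma$ be the interior of the set of products $\exp(v_1)\cdots\exp(v_k)$, where the $v_i$ are horizontal, $\sy(v_i)\ge\sigma|v_i|$, and $\sum|v_i|\le1/\sigma$. By Krener's theorem \cite{Kre}, the set that can be reached in any positive time by following a bracket-generating family of vector fields forward has nonempty interior. Hence $0\in\overline{\cS_{1/2}}$. The open set $\cS=\bigcup_\sigma\cS_\sigma$ is invariant under every $D_{a,b}$, and its closure contains $\exp(v)$ whenever $v$ is horizontal and $\sy(v)\ge0$.

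For measurable $f\colon F\to\{0,1\}$, let
\[
\sm_\sigma(f)=\int_{\sB(1/\sigma)}\int_{\cS_\sigma}(f(u)-f(uw))_+\ud w\ud u.
\]
We call $f$ \emph{$\sigma$--monotone} if $\sm_\sigma(f)\le\sigma$. This condition becomes stronger as $\sigma$ decreases. Let $\cK$ be the set of $f$ with $\sm_\sigma(f)=0$ for all $\sigma$. If $f\in\cK$, then $f\le f(\cdot\,w)$ almost everywhere for each $w\in\overline\cS$, so $\sX_if=0$ and $\sY f\ge0$ as distributions. The class $\cK$ is invariant under left translations and under the maps $D_{a,b}$.

\begin{lemma}\label{lem:compact}
If $f_k$ is $\sigma_k$--monotone and $\sigma_k\to0$, then a subsequence converges in $L_1^{\mathrm{loc}}$ to an element of $\cK$. In particular, $\cK$ is compact.
\end{lemma}

\begin{proof}
Let $B$ be a ball, let $0<\delta<1$, and let $\cO'$ be a ball in $\cS_{1/2}\cap\sB(\delta)$. For $w\in\cO'$,
\[
\int_B|f_k(uw)-f_k(u)|\ud u\le2\int_B(f_k(u)-f_k(uw))_+\ud u+|Bw\mathbin{\triangle}B|.
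\]
Average over $w$. For large $k$, we find that $f_k$ is within $O_B(\delta)$ in $L_1(B)$ of the function $u\mapsto|\cO'|^{-1}\int_{u\cO'}f_k$. These averages are equicontinuous, so $(f_k)$ is precompact. Each $\sm_\sigma$ is continuous, so every limit lies in $\cK$.
\end{proof}

Since $\cS$ is open, each $f\in\cK$ has the following cone property (compare \cite{BL2}):
\begin{equation}\label{eq:cone}
\begin{aligned}
&f=1\text{ a.e.\ on }u\cS&&\text{if }u\in\spt f,\\
&f=0\text{ a.e.\ on }u'\cS^{-1}&&\text{if }u'\in\spt(1-f).
\end{aligned}
\end{equation}
It follows that if $f_k\to f$ in $\cK$, then limits of points of $\spt f_k$ lie in $\spt f$. The same holds for $1-f_k$ and $1-f$.

We measure the failure of $f$ to be the indicator of a half-space $\{\sy>a\}$ by its \emph{inversion}
\[
I(f)=\int_{\sB(R_0)}\int_{\sB(R_0)}f(u)(1-f(u'))(\sy(u')-\sy(u))_+\ud u\ud u'.
\]
This is continuous in $L_1^{\mathrm{loc}}$. Fix a ball $\cO\subset\cS_{1/2}\cap\sB(\frac14)$ and let $\theta=|\cO|^2/16$. The next lemma follows directly from the definition of $I$.

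\begin{lemma}\label{lem:pair}
Let $u,u'\in\sB(R_0-1)$ satisfy $\sy(u')-\sy(u)\ge1$. If $f=1$ on at least half of $u\cO$ and $f=0$ on at least half of $u'\cO^{-1}$, then $I(f)\ge2\theta$.
\end{lemma}

Conversely, there is a $c_1>0$ such that if $I(f)\ge\theta/2$, then
\begin{equation}\label{eq:inverted}
\sy(w')-\sy(w)\ge c_1\quad\text{for some }w\in\sB(R_0)\cap\spt f,\ w'\in\sB(R_0)\cap\spt(1-f).
\end{equation}

\begin{lemma}\label{lem:mass}
There is a $\sigma_0>0$ such that if $f$ is $\sigma_0$--monotone and $I(f)>\theta$, then
\[
\int_{\sB(1/\sigma_0)}|f(u\exp\sY)-f(u)|\ud u\ge\sigma_0.
\]
\end{lemma}

\begin{proof}
Otherwise, Lemma~\ref{lem:compact} gives an $f\in\cK$ with $I(f)\ge\theta$ and $f(\cdot\exp\sY)=f$. Since $\sY f\ge0$, this forces $\sY f=0$. Then $f$ is constant and $I(f)=0$, a contradiction.
\end{proof}

\subsection{Inversion in short boxes}
Write $D_\tau=D_{\tau,1}$ and $f_{u,\tau}(w)=f(uD_\tau w)$. The main estimate of this section is the following.

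\begin{prop}\label{prop:model}
There is a $c>0$ such that for all $f\in\cK$ and $0<\tau\le1$,
\[
|\{u\in\sB(1):I(f_{u,\tau})\ge\theta/2\}|\lesssim\tau^{2+c}.
\]
\end{prop}

For $0\le l<s$, let $U_{i,l}=\ad_\sY^l\sX_i$. Note that $D_\tau U_{i,l}=\tau U_{i,l}$. Put
\[
\Delta_l(f)=\sum_i\int_0^1\int_F|f(w\exp(tU_{i,l}))-f(w)|\,e^{-\|w\|}\ud w\ud t.
\]
These functionals are continuous on $\cK$, and $\Delta_0=0$ there. The $U_{i,l}$ generate the subalgebra $\ker\sy$, since the subalgebra they generate contains the $\sX_i$ and is preserved by $\ad_\sY$. So if $f\in\cK$ and $\Delta_l(f)=0$ for all $l$, then $f$ is a nondecreasing function of $\sy$. We will control the $\Delta_l$ one at a time, using the next lemma.

\begin{lemma}\label{lem:fisher}
Let $1\le l<s$. If $f\in\cK$ and $\Delta_{l-1}(f)=0$, then for $0<\tau\le1$,
\[
\int_{\sB(2)}\Delta_l(f_{u,\tau})^{5/2}\ud u\lesssim\tau^{5/2}.
\]
\end{lemma}

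\begin{proof}[Proof of Proposition~\ref{prop:model}]
Fix $f\in\cK$ and $\tau_0\le1$, and let $\cB$ be the set in the proposition for $\tau=\tau_0$. Let $\cK'$ be the set of elements of $\cK$ that satisfy \eqref{eq:inverted}. It is compact by the remark after \eqref{eq:cone}, and it contains no nondecreasing function of $\sy$. Hence $\max_l\Delta_l\ge\eta_1$ on $\cK'$ for some constant $\eta_1>0$.

If $\tau\ge\tau_0$, then $D_{\tau_0/\tau}$ preserves $\sy$ and maps $\sB(R_0)$ into itself. Thus $f_{u,\tau}\in\cK'$ for all $u\in\cB$ and all $\tau\ge\tau_0$. Define
\[
\cB_l(\tau,\eta)=\{u\in\cB:\Delta_l(f_{u,\tau})\ge\eta\},\qquad\cV_\tau(\cA)=\tau^{-2}|\cA\cdot D_\tau\sB(1)|.
\]
Then $\cB=\bigcup_l\cB_l(\tau,\eta_1)$ for $\tau\ge\tau_0$.

We claim that for all $l\ge1$, $\eta>0$, and $L\ge2$, there is an $\eta'=\eta'(L)>0$ such that for all $\tau>0$,
\begin{equation}\label{eq:level}
\cV_\tau(\cB_l(\tau,\eta))\le C\eta^{-5/2}L^{-1/2}\cV_{L\tau}(\cB)+CL^2\cV_{L\tau}(\cB_{l-1}(L\tau,\eta')).
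\end{equation}
By Lemma~\ref{lem:fisher} and the compactness of $\cK$, we can choose $\eta'$ so that every $f'\in\cK$ with $\Delta_{l-1}(f')<\eta'$ satisfies
\begin{equation}\label{eq:approxfisher}
\int_{\sB(2)}\Delta_l(f'_{u,1/L})^{5/2}\ud u\lesssim L^{-5/2}.
\end{equation}
After applying $D_{L\tau}^{-1}$ to $f$ and $\cB$, we may assume that $L\tau=1$. Let $\cZ$ be a maximal $1$--separated subset of $\cB$. The set $\cA=\cB_l(\tau,\eta)\cdot D_\tau\sB(1)$ is covered by the balls $\sB(z,2)$, $z\in\cZ$. Left translation by an element of $\sB(1)$ changes $\Delta_l$ by a factor of at most $e$, so $\Delta_l(f_{u,\tau})\ge\eta/e$ for all $u\in\cA$.

If $\Delta_{l-1}(f_{z,1})<\eta'$, then \eqref{eq:approxfisher} gives $|\cA\cap\sB(z,2)|\lesssim(\eta L)^{-5/2}$. There are $O(\cV_1(\cB))$ such points $z$. The other points of $\cZ$ lie in $\cB_{l-1}(1,\eta')$, so their number is $O(\cV_1(\cB_{l-1}(1,\eta')))$. Summing over $z$ and multiplying by $\tau^{-2}=L^2$ proves \eqref{eq:level}.

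Now we show by induction on $l$ that for all $\eta,\delta>0$, there is an $L_*\ge2$, independent of $f$ and $\tau_0$, such that for all $\tau>0$,
\[
\cV_\tau(\cB_l(\tau,\eta))\le\delta\sup_{2\le L\le L_*}\cV_{L\tau}(\cB).
\]
For $l=0$, the set on the left is empty. For $l\ge1$, choose $L$ so that the first coefficient in \eqref{eq:level} is at most $\delta/2$. Then apply the case $l-1$, with $\eta'$ and $\delta/(2CL^2)$, to the second term.

Taking $\eta=\eta_1$ and $\delta=1/(2s)$ and summing over $l$, we obtain
\[
\cV_\tau(\cB)\le\frac12\sup_{2\le L\le L_*}\cV_{L\tau}(\cB)\qquad\text{for }\tau\ge\tau_0.
\]
Since $\cB\subset\sB(1)$, we have $\cV_\tau(\cB)\lesssim1$ for $1\le\tau\le L_*$. Iterating gives $\cV_{\tau_0}(\cB)\lesssim\tau_0^c$ with $c=\log2/\log L_*$. Hence $|\cB|\lesssim\tau_0^{2+c}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fisher}]
We first note that if $P$ is a polynomial of degree less than $s$ that is nonnegative on $\R$, then
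\begin{equation}\label{eq:poly}
\int_0^1|P'|^{5/2}P^{-3/2}\ud t\lesssim\int_0^1P\ud t.
\end{equation}
We may assume that $P$ is nonconstant and that the right side is $1$. Let $t\in[0,1]$ and let $z$ be the complex root of $P$ nearest to $t$. Then $|P'(t)/P(t)|\le s/|t-z|$. We also have $P(t)\lesssim|t-z|^2$. This is clear if $|t-z|\ge1$. Otherwise, it holds because $(t-z)(t-\bar z)$ divides $P$ and the quotient has bounded coefficients. The integrand in \eqref{eq:poly} is thus $\lesssim\sum_z|t-z|^{-1/2}$, which proves \eqref{eq:poly}.

Averaging left translates of $f$ preserves the relations $\sY f\ge0$ and $U_{i,l-1}f=0$. We may therefore assume that $f$ is smooth, with values in $[0,1]$. Fix $i$, and let $U=U_{i,l-1}$, $U'=U_{i,l}$, and $p=\sY f\ge0$. Since $f$ is invariant under right translation by $\exp(tU)$,
\[
p(u\exp(tU))=(\Ad_{\exp(tU)}\sY)f(u).
\]
This is a nonnegative polynomial in $t$ of degree less than $s$. Differentiating at $t=0$ gives $Up=-U'f$. In particular, $U'f=0$ wherever $p=0$.

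Let $J=|U'f|^{5/2}p^{-3/2}$, with $J=0$ where $p=0$. Integration by parts against a cutoff function shows that $p$ has bounded integral on every unit ball. By \eqref{eq:poly} and the right-invariance of Haar measure, so does $J$.

Let $\tilde f=f_{u,\tau}$. Then $\sY\tilde f(w)=p(uD_\tau w)$ and $U'\tilde f(w)=\tau(U'f)(uD_\tau w)$. The $i$th term of $\Delta_l(\tilde f)$ is at most a constant times
\[
\int|U'\tilde f|e^{-\|w\|}\ud w\le\tau\left(\int\sY\tilde f\,e^{-\|w\|}\ud w\right)^{3/5}\left(\int J(uD_\tau w)e^{-\|w\|}\ud w\right)^{2/5},
\]
by H\"older's inequality. The first integral on the right is $O(1)$, again by integration by parts. Moreover,
\[
\int_{\sB(2)}J(uD_\tau w)\ud u\le\int_{\sB(2+\|w\|)}J\lesssim|\sB(2+\|w\|)|,
\]
which grows polynomially in $\|w\|$. Raise the previous estimate to the power $\frac52$ and integrate over $u\in\sB(2)$ to finish the proof.
\end{proof}

\subsection{Comparing short and long boxes}
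We now convert Proposition~\ref{prop:model} into an inequality that can be iterated. It bounds the inverted short boxes in terms of inverted boxes that are much longer and somewhat thinner.

\begin{prop}\label{prop:step}
There are a dyadic $M\ge2$ and a $K_0\ge1$ with the following property. For every $\delta>0$ and every sufficiently large $L$, there is a $\sigma>0$ such that every $\sigma$--monotone $f$ satisfies
\begin{multline*}
|\{u\in\sB(1):I(f(uD_{1/L,M}\,\cdot))>\theta/2\}|\\
\le\delta L^{-2}|\{u\in\sB(K_0):I(f(u\,\cdot))>\theta\}|.
\end{multline*}
\end{prop}

\begin{proof}
Choose $M\ge1/c_1$, and let $K_0=2+MR_0$ and $D=D_{1/L,M}$. First let $f\in\cK$, and let
\[
\cA=\{u\in\sB(1):I(f(uD\,\cdot))\ge\theta/2\}.
\]
Proposition~\ref{prop:model}, applied to $f\circ D_{1,M}$, gives $|\cA|\lesssim L^{-2-c}$. So $|\cA|<\delta L^{-2}|\sB(1)|$ when $L$ is large.

Suppose that $u\in\cA$, and let $w,w'$ be as in \eqref{eq:inverted} for the function $f(uD\,\cdot)$. Put
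\[
v=uDw,\qquad v'=uDw'\exp\big((1-M\sy(w')+M\sy(w))\sY\big).
\]
Then $v\in\spt f$. The coefficient of $\sY$ in the definition of $v'$ is nonpositive, so $v'\in\spt(1-f)$. Also, $\sy(v')-\sy(v)=1$. As $L\to\infty$, the map $D$ converges to $w\mapsto\exp(M\sy(w)\sY)$ uniformly on $\sB(R_0)$. Hence $d(v,v')\le2$ for large $L$. By \eqref{eq:cone} and Lemma~\ref{lem:pair}, we have $I(f(u'\,\cdot))\ge2\theta$ for all $u'$ in the ball $\sB(v,1)\subset\sB(K_0)$.

Fix such an $L$. Suppose that the proposition fails for $\sigma_k$--monotone functions $f_k$ with $\sigma_k\to0$. We may assume that $f_k\to f\in\cK$. The functions $u\mapsto I(f_k(uD\,\cdot))$ and $u\mapsto I(f_k(u\,\cdot))$ then converge locally uniformly. The left side is positive for each $k$, so the set $\cA$ associated to $f$ is nonempty. The upper limit of the left side is at most $|\cA|$, while the lower limit of the right side is at least $\delta L^{-2}|\sB(1)|$. This is a contradiction.
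\end{proof}

\section{Approximate monotonicity}\label{sec:monotone}

For the rest of the paper, $E\subset G$ is $\Lambda$--regular and $0\in\Gamma=\partial E$. Let $K=K_0+5$. Let $\delta_1>0$ be a small constant, depending only on $G$, which we specify in Section~\ref{sec:counting}. Fix a dyadic $L\ge K$ and a $\sigma\le\sigma_0$ for which Proposition~\ref{prop:step} holds with $\delta=\delta_1$. Let $K_1=K+2/\sigma$.

We use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Theorem 4.1]{HK}. These are finitely many sequences of nested Borel partitions of $G$ into \emph{cubes}. For some $\kappa\in(0,1)$, each cube of generation $k$ has diameter $\lesssim\kappa^k$ and contains a ball of radius $\gtrsim\kappa^k$. Every ball of radius $r$ lies in a cube of diameter $\lesssim r$ from one of the systems.

For dyadic $A\le1$, let $\cZ_A$ be a maximal $A$--separated subset of $\Gamma\cap B(0,1)$. For $z\in\cZ_A$, choose a cube $S=S(z,A)$ of diameter $\lesssim A$ that contains $B(z,2K_1A)$. Let $\nu_{z,A}$ be a unit vector with $\langle\nu_{z,A},D\one_E(S)\rangle=|D\one_E(S)|$. For a unit vector $\nu$, put
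\[
\gamma_\nu(\xi)=|\xi|-\langle\nu,\xi\rangle.
\]
This function is nonnegative, subadditive, and positively homogeneous. Define the \emph{excess}
\[
e_n(z,A)=\sum_{S'}\gamma_{\nu_{z,A}}(D\one_E(S'))=\sum_{S'}|D\one_E(S')|-|D\one_E(S)|,
\]
where $S'$ ranges over the descendants of $S$ after $n$ generations. Let $\cE_n(A)=\sum_{z\in\cZ_A}e_n(z,A)$. Each cube is chosen $O(1)$ times. In each system, the sum of the excesses over all generations telescopes, so \eqref{eq:per} gives
\begin{equation}\label{eq:energy}
\sum_{A}\cE_n(A)\lesssim n.
\end{equation}

The excess controls a smooth approximation of $\one_E$.

\begin{lemma}\label{lem:smooth}
Let $z\in\Gamma$, $R>0$, and $0<\delta\le\frac12$. There is a smooth $\tilde f\colon G\to[0,1]$ that equals $\one_E$ on $B(z,R)\setminus\Gamma_{\delta R}$ and has the following property. Let $\{S'\}$ be a finite family of disjoint Borel sets of diameter at most $\delta^CR$ that meet and cover $B(z,2R)$, and let $\nu$ be a unit vector. Then
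\[
\gamma_\nu(\nabla\tilde f)\le\psi+\delta/R\quad\text{on }B(z,R),
\]
where $\psi\ge0$ and $\int\psi\le\sum_{S'}\gamma_\nu(D\one_E(S'))$.
\end{lemma}

\begin{proof}
We may assume that $z=0$ and $R=1$. Let $\omega$ be the dilate of a fixed smooth probability density to $B(0,c\delta^s)$, and let $\tilde f(x)=\int\omega(b)\one_E(bx)\ud b$. By \eqref{eq:conj}, we have $d(bx,x)\le\delta$ for $x\in B(0,1)$ and $b\in\spt\omega$. So $\tilde f=\one_E$ on $B(0,1)\setminus\Gamma_\delta$.

Left translations commute with $\nabla$, so
\[
\nabla\tilde f(x)=\int\omega(vx^{-1})\ud(D\one_E)(v).
\]
For $x\in B(0,1)$, the function $v\mapsto\omega(vx^{-1})$ is supported in $B(0,2)$, and its Lipschitz constant is $O(\delta^{-s(Q+s)})$. Choose points $v_{S'}\in S'$. If $C$ is large, then \eqref{eq:per} gives
\[
\Big|\nabla\tilde f(x)-\sum_{S'}\omega(v_{S'}x^{-1})D\one_E(S')\Big|\le\frac\delta2.
\]
We may therefore take $\psi(x)=\sum_{S'}\omega(v_{S'}x^{-1})\gamma_\nu(D\one_E(S'))$.
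\end{proof}

\begin{lemma}\label{lem:monotone}
Let $z\in\cZ_A$, $0<\eps\le1$, $h=\eps A$, and $T=T_{\nu_{z,A},A,h}$. Let $n\ge C\log(2/\eps)$. Outside a subset of $B(z,KA)$ of measure $O(A\eps^{-1}e_n(z,A))$, every $x\in B(z,KA)$ has the following properties.
\begin{enumerate}
\item The function $\one_E(xT(\cdot))$ is $\sigma$--monotone.
\item If $x\in E$ and $d(x,\Gamma)\ge h/(2\Lambda)$, then $xT(w)\in E$ for at least half of the $w\in\cO$.
\item If $x\notin E$ and $d(x,\Gamma)\ge h/(2\Lambda)$, then $xT(w)^{-1}\notin E$ for at least half of the $w\in\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu=\nu_{z,A}$, $R=K_1A$, and $\delta=c\eps$, where $c$ is small. Apply Lemma~\ref{lem:smooth} to $B(z,R)$ and to the descendants of $S(z,A)$ after $n$ generations. This gives $\tilde f$ and $\psi$ with $\int\psi\le e_n(z,A)$.

Let $v$ be a horizontal unit vector in $F$ with $\sy(v)\ge\sigma$, and let $a=Tv/A$. Then $|a|\le1$ and $\langle a,\nu\rangle\ge\sigma\eps$, so $|\nu-\sigma\eps a|\le1$. Consequently,
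\begin{equation}\label{eq:descent}
-\langle Tv,\xi\rangle\le\frac{A}{\sigma\eps}\gamma_\nu(\xi)\qquad\text{for all }\xi\in V_1.
\end{equation}
For $w\in\cS_\sigma$, let $\cN_w$ be the set of $x\in B(z,(K+1/\sigma)A)$ such that $x\in E\setminus\Gamma_{\delta R}$ and $xT(w)\notin E\cup\Gamma_{\delta R}$. Join $0$ to $w$ by a path $p$ of length $\ell\le1/\sigma$ whose velocity vectors are of the above form. If $x\in\cN_w$, then $\tilde f$ decreases from $1$ to $0$ along $xT(p)$. By \eqref{eq:descent},
\[
1\le\frac{A}{\sigma\eps}\int_0^\ell\psi(xT(p(t)))\ud t+\frac{A\delta}{\sigma^2\eps R}.
\]
The last term is at most $\frac12$. Integrating over $x\in\cN_w$ gives
\begin{equation}\label{eq:Nw}
|\cN_w|\lesssim A\eps^{-1}e_n(z,A).
\end{equation}

Let $x\in B(z,KA)$. By Lemma~\ref{lem:layer}, the set of $u\in\sB(2/\sigma)$ with $xT(u)\in\Gamma_{\delta R}$ has measure $\lesssim\delta R/h=cK_1$. We choose $c$ so that this is small and $\delta R<h/(2\Lambda)$. Then
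\[
\sm_\sigma\big(\one_E(xT(\cdot))\big)\le\frac\sigma2+\int_{\sB(1/\sigma)}\int_{\cS_\sigma}\one_{\cN_w}(xT(u))\ud w\ud u.
\]
If (2) fails, then $x\in\cN_w$ for at least a quarter of the $w\in\cO$. If (3) fails, then $xT(w)^{-1}\in\cN_w$ for at least a quarter of the $w\in\cO$. In each of the three cases, the measure bound follows from \eqref{eq:Nw}, Fubini's theorem, and Markov's inequality.
\end{proof}

We also need to compare the normals at different scales.

\begin{lemma}\label{lem:normals}
Let $r\le A\le1$ be dyadic. For $z\in\cZ_r$, let $z'$ be a nearest point of $\cZ_A$. If $0<t\le1$ and $n\ge C\log(2A/(rt))$, then
\[
t^2r^{Q-1}\,\#\{z\in\cZ_r:|\nu_{z,r}-\nu_{z',A}|>t\}\lesssim\cE_n(r)+\cE_n(A).
\]
\end{lemma}

\begin{proof}
Let $z$ be one of the points being counted, and write $\nu=\nu_{z,r}$ and $\nu'=\nu_{z',A}$. Then
\[
\gamma_\nu(\xi)+\gamma_{\nu'}(\xi)\ge(2-|\nu+\nu'|)|\xi|\ge t^2|\xi|/4.
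\]
Let $\tilde f$ be given by Lemma~\ref{lem:smooth} for $B(z,3r)$, with $\delta=ct^2$. It equals $1$ on one ball of radius $r/(2\Lambda)$ in $B(z,r)$ and $0$ on another. The Poincar\'e inequality therefore gives $\int_{B(z,3r)}|\nabla\tilde f|\gtrsim r^{Q-1}$.

Apply the bound in Lemma~\ref{lem:smooth} twice, once with $\nu$ and the descendants of $S(z,r)$, and once with $\nu'$ and the descendants of $S(z',A)$. If $c$ is small, we can absorb the terms involving $\delta$, and we get
\[
t^2r^{Q-1}\lesssim e_n(z,r)+\sum_{S'\cap B(z,6r)\ne\emptyset}\gamma_{\nu'}(D\one_E(S')).
\]
Here $S'$ ranges over the descendants of $S(z',A)$ after $n$ generations. Each $S'$ meets $O(1)$ of the balls $B(z,6r)$, so summing over $z$ proves the lemma.
\end{proof}

\section{Counting inverted boxes}\label{sec:counting}

For dyadic $A,\eps\le1$ and $z\in\cZ_A$, let
\[
\cI(z,A,\eps)=\big\{x\in B(z,KA):I\big(\one_E(xT_{\nu_{z,A},A,\eps A}(\cdot))\big)>\theta\big\}
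\]
and
\[
\Psi(A,\eps)=\frac\eps A\sum_{z\in\cZ_A}|\cI(z,A,\eps)|.
\]
Thus $\Psi$ is $\eps^2$ times the volume occupied by the inverted boxes, divided by their thickness.

\begin{prop}\label{prop:count}
For every dyadic $\eps\le1$, we have $\sum_A\Psi(A,\eps)\lesssim\log(2/\eps)$.
\end{prop}

This is a consequence of the following recursive bound.

\begin{lemma}\label{lem:recursion}
If $LA\le1$ and $n\ge C\log(2/\eps)$, then
\[
\Psi(A,\eps)\le\frac12\Psi\Big(LA,\frac{\eps}{LM}\Big)+C\big(\cE_n(A)+\cE_n(LA)\big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
If $LA>1$, then $\Psi(A,\eps)\lesssim1$ trivially. Otherwise, iterate Lemma~\ref{lem:recursion} until the length exceeds $1/L$. In the $k$th step, we may take $n\approx k+\log(2/\eps)$. For each $k$, there are $O(1)$ values of $A$ for which the iteration stops after $k$ steps. By \eqref{eq:energy},
\[
\sum_A\Psi(A,\eps)\lesssim\sum_{k\ge0}2^{-k}\big(1+k+\log(2/\eps)\big)\lesssim\log(2/\eps).\qedhere
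\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:recursion}]
Let $h=\eps A$, $A'=LA$, and $\eps'=\eps/(LM)$, so that $\eps'A'=h/M$. Let $D=D_{1/L,M}$. For $z\in\cZ_A$, let $z'$ be a nearest point of $\cZ_{A'}$. We call $z$ \emph{aligned} if $|\nu_{z,A}-\nu_{z',A'}|\le b\eps$.

The constant $b\in(0,1)$ is chosen as follows. Let $\Theta$ be an automorphism of $F$ induced by a linear map of the first layer. After a change of variables, the kernel that defines $I(f\circ\Theta)$ converges in $L_1$ to the kernel that defines $I(f)$ as $\Theta$ tends to the identity. We choose $b$ so that
\begin{equation}\label{eq:shear}
|I(f\circ\Theta)-I(f)|\le\theta/2
\end{equation}
for all $f\colon F\to\{0,1\}$ whenever $\Theta$ is within $b$ of the identity on the first layer.

\smallskip
\textbf{Points that are not aligned.} Let $\nu=\nu_{z,A}$ and $T=T_{\nu,A,h}$. Suppose that $x\in\cI(z,A,\eps)$ satisfies part (1) of Lemma~\ref{lem:monotone}. By Lemma~\ref{lem:mass},
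\[
\int_{\sB(1/\sigma_0)}|\one_E(xT(u)\exp(h\nu))-\one_E(xT(u))|\ud u\ge\sigma_0.
\]
By \eqref{eq:per}, the integral of the left side over $x\in B(z,KA)$ is $O(hA^{Q-1})$. Therefore
\[
\frac\eps A|\cI(z,A,\eps)|\lesssim\eps^2A^{Q-1}+e_n(z,A).
\]
By Lemma~\ref{lem:normals} with $t=b\eps$, the points that are not aligned contribute $O(\cE_n(A)+\cE_n(A'))$ to $\Psi(A,\eps)$.

\smallskip
\textbf{Aligned points.} Fix $z'\in\cZ_{A'}$. Let $\nu'=\nu_{z',A'}$ and $T'=T_{\nu',A',h/M}$, so that $T'D=T_{\nu',A,h}$. Put
\[
\cJ=\big\{x\in B(z',2A'):I\big(\one_E(xT'D(\cdot))\big)>\theta/2\big\}.
\]
Let $z$ be an aligned point associated to $z'$. There is a rotation of $V_1$ that takes $\nu'$ to $\nu_{z,A}$ and is within $b\eps$ of the identity. Conjugating it by $T'D$ on the first layer, we can write
\[
T_{\nu_{z,A},A,h}=T'D\,\Theta\,O.
\]
Here $\Theta$ is within $b$ of the identity, and $O$ is an isometric automorphism of $F$ that preserves $\sy$. Since $O$ preserves $I$ and $KA\le A'$, \eqref{eq:shear} gives $\cI(z,A,\eps)\subset\cJ$. The balls $B(z,KA)$ have overlap at most some $C_K$ that depends only on $G$ and $K$. So the sum of $|\cI(z,A,\eps)|$ over these $z$ is at most $C_K|\cJ|$.

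By the right-invariance of Haar measure,
\[
|\sB(1)|\,|\cJ|=\int_{B(z',3A')}|\{u\in\sB(1):xT'(u)\in\cJ\}|\ud x.
\]
If $\one_E(xT'(\cdot))$ is $\sigma$--monotone, then Proposition~\ref{prop:step} and the inequality $K\ge K_0+3$ bound the integrand by
\[
\delta_1L^{-2}|\{u\in\sB(K_0):xT'(u)\in\cI(z',A',\eps')\}|.
\]
By Lemma~\ref{lem:monotone}, the remaining $x$ have measure $\lesssim A'e_n(z',A')/\eps'$. Thus
\[
|\cJ|\le\delta_1L^{-2}\frac{|\sB(K_0)|}{|\sB(1)|}|\cI(z',A',\eps')|+C\frac{A'}{\eps'}e_n(z',A').
\]
Multiply by $C_K\eps/A=C_KL^2M\eps'/A'$ and sum over $z'$. The lemma follows if we take
\[
\delta_1=\frac{|\sB(1)|}{2C_KM|\sB(K_0)|}.
\]
This number does not depend on $L$ or $\sigma$, as required in Section~\ref{sec:monotone}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a translation and a dilation, we may assume that $x_0=0$ and $R=1$. Write $q_+=q_+(G)$. For $x\in\Gamma\cap B(0,1)$ and dyadic $r\le1$, let $z(x)$ be a nearest point of $\cZ_r$. For dyadic $t\le\frac14$, consider the set of pairs $(x,x')\in\Gamma\times\Gamma$ such that
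\[
x\in B(0,1),\qquad d(x,x')\le r,\qquad4tr\le|\langle\nu_{z(x),r},\overline{x'}-\bar x\rangle|<8tr.
\]
Let $P(r,t)$ be $r^{1-Q}$ times the $\mu\times\mu$--measure of this set. We will prove that
\begin{equation}\label{eq:weak}
\sum_rP(r,t)\lesssim t^{-q_+}\log(1/t).
\end{equation}
This implies the theorem. Indeed, using the vertical hyperplane through $x$ with normal $\nu_{z(x),r}$, we find that for $q>q_+$,
\[
\sum_r\int_{B(0,1)}\beta_{\Gamma,q}(x,r)^q\ud\mu(x)\lesssim_q\sum_tt^q\sum_rP(r,t)\lesssim_q1.
\]

Fix $t$, and let $\eps$ be the largest dyadic number that is at most $t^{q_+/2}$. For each $r$, let $h=tr$ and $A=h/\eps\ge r$. There are $O(\log(1/t))$ values of $r$ with $A>1$, and each has $P(r,t)\lesssim1$. We may thus assume that $A\le1$. Let $n=\lceil C\log(1/t)\rceil$.

Consider a pair $(x,x')$ counted by $P(r,t)$. Let $z'$ be a point of $\cZ_A$ nearest to $z(x)$, and let $\nu=\nu_{z',A}$. By Lemma~\ref{lem:normals}, the pairs with $|\nu_{z(x),r}-\nu|>t$ contribute $O(t^{-2}(\cE_n(r)+\cE_n(A)))$ to $P(r,t)$. For each of the other pairs, we can label the two points $x_-,x_+$ so that
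\[
3h\le\langle\nu,\overline{x_+}-\overline{x_-}\rangle\le9h.
\]
By the corkscrew condition, there are balls $B_-\subset B(x_-,h)\cap E$ and $B_+\subset B(x_+,h)\setminus E$ that have radius $h/(2\Lambda)$ and lie at distance at least $h/(2\Lambda)$ from $\Gamma$. Both are contained in $B(z',KA)$.

Let $T=T_{\nu,A,h}$. Let $\cN(z')$ be the union of $\cI(z',A,\eps)$ and the exceptional set in Lemma~\ref{lem:monotone}. We claim that $B_-$ or $B_+$ is contained in $\cN(z')$. Otherwise, choose $a_-\in B_-$ and $a_+\in B_+$ outside $\cN(z')$. Then
\[
d(a_-,a_+)\le3r,\qquad h\le\langle\nu,\overline{a_+}-\overline{a_-}\rangle\le11h.
\]
By Lemma~\ref{lem:contain}, $a_+=a_-T(w)$ for some $w\in\sB(R_0-1)$, and $\sy(w)\ge1$. Let $f=\one_E(a_-T(\cdot))$. By parts (2) and (3) of Lemma~\ref{lem:monotone}, $f=1$ on at least half of $\cO$, and $f=0$ on at least half of $w\cO^{-1}$. Lemma~\ref{lem:pair} gives $I(f)\ge2\theta$. So $a_-\in\cI(z',A,\eps)$, which is a contradiction.

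Thus one of the points $x_\pm$ satisfies $|B(x_\pm,h)\cap\cN(z')|\gtrsim h^Q$. By Fubini's theorem and Ahlfors regularity, the points of $\Gamma$ with this property have $\mu$--measure $O(|\cN(z')|/h)$. Each of them can be paired only with points in a set of measure $O(r^{Q-1})$. Summing over $z'$ and using $h=\eps A$, we obtain
\[
P(r,t)\lesssim t^{-2}\big(\cE_n(r)+\cE_n(A)\big)+\eps^{-2}\big(\Psi(A,\eps)+\cE_n(A)\big).
\]
The map $r\mapsto A$ is injective, and $t^{-2}\le\eps^{-2}\approx t^{-q_+}$. Hence \eqref{eq:weak} follows from \eqref{eq:energy} and Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
By Theorems~\ref{thm:main} and \ref{thm:sharp}, $q_-(G')\le q_c(G)\le q_+(G)$ for every nonabelian graded quotient $G'$ of $G$. In particular, $2\le q_c(G)\le2s$.

Suppose that $G$ is free. Let $H\subset V_1$ be a hyperplane, let $0\ne X\in H$, and let $Y\in V_1\setminus H$. The Lie algebra is graded by the degree in $Y$, and $\ad_Y^{s-1}X$ is a nonzero element of degree $s-1$. Thus $j_s(H)=s-1$ for every $H$, and $q_-(G)=2s$. This proves (1).

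Next, suppose that $[H,H]\ne V_2$ for some $H$. Let $\ell$ be a nonzero functional on $V_2$ that vanishes on $[H,H]$. Then $\ell([\cdot,\cdot])=a\wedge b$ for some $a,b\in V_1^*$, and $(a,b,\ell)$ defines a graded homomorphism onto $\HH_1$. Under the hypothesis of (2), we therefore have $V_2=[H,H]$ for every $H$. By induction and the Jacobi identity, the subalgebra generated by $H$ contains $V_k$ for all $k\ge2$. So $j_k(H)=0$ and $q_+(G)=2$.

Finally, $q_-(\HH_1)=4$, which gives the lower bound in (3). If $s=2$, then $q_+(G)\le4$. Suppose that $G$ is unitriangular. Every hyperplane $H\subset V_1$ misses one of the elementary matrices $E_{i,i+1}$, and this matrix lies in an abelian ideal. Brackets that contain it twice therefore vanish, so $j_k(H)\le1$ and $q_+(G)\le4$.
\end{proof}

\end{document}
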